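\documentclass{article}
\usepackage{amssymb, amsmath, amsthm, amsfonts}

\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Sp}{\mathcal{S}_p}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title{Birational Actions of Groups of Lie Type in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

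\begin{abstract}
Cantat proved that a complex variety with a faithful birational action of $\mathrm{PGL}_{r+1}(\mathbb{C})$ has dimension at least $r$. Work of Cantat and Xie extends this bound to all fields of characteristic zero. We prove it in characteristic $p$, for every variety $X$ and every simple algebraic group of relative rank $r$ over an infinite field. In fact, only finitely many finite groups of Lie type in characteristic $p$ whose rank exceeds $\dim X$ embed in $\Bir(X)$, and none does if $X$ is rational. The proof rests on a structural result which bounds the cohomology of the poset of $p$-subgroups of a finite group of birational transformations. It does not assume resolution of singularities.\\
keywords: birational transformation, group of Lie type, Tits building, Smith theory.\\
MSC: 14E07, 14G17, 20D30.
\end{abstract}

\section{Introduction}

This paper establishes a topological constraint on the finite groups $G$ which act birationally on a variety $X$ in characteristic $p>0$. The constraint applies when the fixed locus of a Sylow $p$-subgroup of $G$ has the same mod $p$ cohomology as $X$, in the limit over all birational models. The conclusion is that the poset of nontrivial $p$-subgroups of $G$ has no mod $p$ cohomology in degrees $\geq \dim X$. For a group of Lie type in characteristic $p$, this poset is homotopy equivalent to the Tits building, and so the Lie rank is at most $\dim X$.

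Our purpose is to decide which of the groups $\mathrm{PGL}_{r+1}(F)$ can act birationally on a variety of a given dimension. In characteristic zero, the answer is known. Cantat \cite{Cantat} showed that an embedding of $\mathrm{PGL}_{r+1}(\mathbb{C})$, as an abstract group, in the group $\Bir(X)$ of birational transformations of a complex variety forces $\dim X \geq r$. His argument uses the uncountability of $\mathbb{C}$. Cantat and Xie \cite{CX} obtained the same inequality for $\mathrm{SL}_{r+1}(\mathbb{Z})$ by $p$-adic analysis, which is a method for characteristic zero. Also, a variety in characteristic zero admits birational actions of only finitely many nonabelian finite simple groups, by work of Prokhorov and Shramov \cite{PS} and Birkar \cite{Birkar}.

Less is available in characteristic $p$. Chen and Shramov \cite{CS} described the structure of the finite subgroups of $\Bir(X)$ when $X$ is a surface, and raised the corresponding questions in higher dimension. Haution \cite{Haution} and Koll\'ar and Zhuang \cite{KZ} bounded the rank of an abelian group of order prime to $p$ which acts regularly on a smooth projective variety with $\chi(\mathcal{O}) \neq 0$. To apply these bounds to a birational action, one needs an equivariant resolution of singularities. We know of no published analogue of Cantat's inequality in characteristic $p$ for varieties of arbitrary dimension. The main result supplies one, together with a version for finite fields.

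\begin{theorem} \label{Tmain}
Let $X$ be a variety of dimension $n$ over an algebraically closed field $k$ of characteristic $p$.
\begin{enumerate}
\item Let $\mathbf{G}$ be an absolutely almost simple algebraic group over an infinite field $F$ of characteristic $p$. If there is a homomorphism $\mathbf{G}(F) \to \Bir(X)$ with finite kernel, then the $F$-rank of $\mathbf{G}$ is at most $n$. In particular, $\mathrm{PGL}_{r+1}(F)$ embeds in $\Bir(X)$ only if $r \leq n$.
\item Up to isomorphism, $\Bir(X)$ contains only finitely many finite groups of Lie type in characteristic $p$ whose Lie rank exceeds $n$.
\item It contains none if $X$ is rational or, more generally, is birational to a smooth projective variety $Y$ with $H^i(Y, \mathcal{O}_Y)=0$ for all $i>0$.
\end{enumerate}
\end{theorem}

The action of $\mathrm{PGL}_{n+1}$ on $\PP^n$ shows that the bound $n$ cannot be lowered in any of the three parts. The exceptions in part (2) are unavoidable, because every finite group acts faithfully on some curve. Part (2) implies that there is no variety in characteristic $p$ on which all finite groups act faithfully by birational transformations. The method also gives lower bounds on essential dimension; for example, $\mathrm{GL}_m(\mathbb{F}_2)$ has essential dimension $m-1$ in characteristic $2$, see Proposition \ref{Ped}. We do not treat the case of equality in part (1), where in characteristic zero $X$ is known to be rational for $\mathbf{G}=\mathrm{PGL}_{n+1}$.

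The proof proceeds as follows. Let $K$ be the function field of $X$ and let $H^*(K)$ be the direct limit of the \'etale cohomology, with coefficients in $\Fp$, of the projective models of $K$. Proposition \ref{Psmooth} shows that any smooth model computes this limit. From this and a theorem of de Jong, we deduce in Proposition \ref{Pfinite} that $H^*(K)$ is always finite dimensional. Smith theory can thus be applied to the system of models. We call a finite $p$-subgroup of $\Bir(X)$ neutral if its fixed locus has cohomology $H^*(K)$. Proposition \ref{Pindex} shows that every elementary abelian $p$-subgroup has a neutral subgroup of bounded index. In a large group of Lie type, this forces a Sylow $p$-subgroup to be neutral, and the structural result, Theorem \ref{Tstruct}, then bounds the rank. The proof of Theorem \ref{Tmain} is completed in Sections \ref{Sacyclic} and \ref{Smain}.

\section{The mod $p$ cohomology of a function field}

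\subsection{Models}

Throughout, $k$ is an algebraically closed field of characteristic $p$. A variety is an integral quasi-projective $k$-scheme, and points are closed unless they are called generic. We write $H^i(Z)$ for $H^i_{\text{\'et}}(Z, \Fp)$. The following facts are standard.

\begin{lemma} \label{Lfacts}
Let $Z$ be a projective $k$-scheme.
\begin{description}
\item{(i)} If $\cF$ is an \'etale sheaf of $\Fp$-vector spaces on $Z$, then $H^i(Z, \cF)=0$ for $i > \dim Z$.
\item{(ii)} The group $H^i(Z)$ is finite. It is the subgroup of $H^i(Z, \mathcal{O}_Z)$ fixed by Frobenius.
\item{(iii)} A finite universal homeomorphism induces an isomorphism on \'etale cohomology.
\end{description}
\end{lemma}

\begin{proof}
See \cite[X, 5.2]{SGA4} for (i) and \cite[VIII, 1.1]{SGA4} for (iii). Part (ii) follows from the Artin--Schreier sequence.
\end{proof}

Let $K$ be a finitely generated extension of $k$ of transcendence degree $n \geq 1$. A {\it model} of $K$ is a normal projective variety with function field $K$. The models form a directed system under domination.

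\begin{definition}
Let $H^i(K)=\varinjlim H^i(X)$, where $X$ runs over the models of $K$. The field $K$ is {\it acyclic} if $H^i(K)=0$ for all $i>0$.
\end{definition}

Note that $H^0(K)=\Fp$ and that $H^i(K)=0$ for $i>n$.

\subsection{Smooth models}

A {\it modification} is a projective birational morphism of varieties. We use the flattening theorem \cite[I, Thm.\ 5.2.2]{RG} in the following form. If $Z \to S$ is a dominant morphism of varieties, then there is a modification $S' \to S$ such that the strict transform of $Z$, that is, the closure of the generic fiber in $Z \times_S S'$, is flat over $S'$. Flatness is preserved by further modifications of $S'$.

Call a point $x$ of a normal variety $X$ {\it good} if the following holds: for each modification $X' \to X$ and each class in $H^i(X'_x)$ with $i>0$, there is a modification $X'' \to X'$ such that the class vanishes in $H^i(X''_x)$. This condition can be checked on an open neighborhood of $x$, since a modification of an open subvariety extends to a modification of the whole variety.

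\begin{lemma} \label{Lline}
If $s$ is a good point of a normal variety $S$, then every point $(s,u)$ of $S \times \PP^1$ is good.
\end{lemma}

\begin{proof}
Let $X' \to S \times \PP^1$ be a modification. The generic fiber of $X' \to S$ is a projective line. Choose a modification $S' \to S$, with $S'$ normal, such that the strict transform of $X'$ is flat over $S'$ and the point $\infty$ of the generic fiber extends to a section. Let $\tilde{X}$ be the normalization of the strict transform. The fibers of $\tilde{X} \to S'$ have dimension $1$. The section lifts to $\tilde{X}$ because $S'$ is normal.

We claim that $H^1(C)=0$, where $C$ is the fiber of $\tilde{X}$ over any point $s' \in S'$. Let $R$ be the strict henselization of $S'$ at $s'$. It is a normal domain; let $E$ be its fraction field. The scheme $\tilde{X}_R$ is normal, and its generic fiber $\PP^1_E$ is dense because $\tilde{X}_R \to \tilde{X}$ is flat. By proper base change, $H^1(C)=H^1(\tilde{X}_R)$. A $\mathbb{Z}/p$-torsor on $\tilde{X}_R$ is trivial along the section, since $R$ is strictly henselian. Its restriction to $\PP^1_E$ is pulled back from $E$, and is therefore trivial. By normality, the torsor is trivial. This proves the claim.

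Now consider the modification $g: \tilde{X} \to S' \times \PP^1$. A fiber $D$ of $g$ is connected by Zariski's Main Theorem, and it is closed in some $C$. By Lemma \ref{Lfacts}(i), the map $H^1(C) \to H^1(D)$ is surjective and $H^i(D)=0$ for $i \geq 2$. Thus $D$ has the cohomology of a point. By proper base change, $g$ induces an isomorphism $H^*(S'_s) \cong H^*(\tilde{X}_{(s,u)})$.

So the pullback to $\tilde{X}_{(s,u)}$ of a class of positive degree on $X'_{(s,u)}$ comes from a class on $S'_s$. Since $s$ is good, the latter vanishes on $S''_s$ for some modification $S'' \to S'$. The original class then vanishes on any modification which dominates both $\tilde{X}$ and $S'' \times \PP^1$.
\end{proof}

\begin{lemma} \label{Letale}
Let $X \to Y$ be an \'etale morphism of normal varieties taking $x$ to $y$. If $y$ is good, then so is $x$.
\end{lemma}

\begin{proof}
If $Y' \to Y$ is a modification, then $X \times_Y Y' \to X$ is a modification whose fiber over $x$ is $Y'_y$. It suffices to show that each modification $X' \to X$ is dominated by one of this form. Choose $Y'$ so that the strict transform $Z$ of $X' \to Y$ is flat over $Y'$. Since $X \times_Y Y'$ is \'etale over $Y'$, the morphism $Z \to X \times_Y Y'$ is flat. It is also projective and birational, so it is an isomorphism. As $Z$ dominates $X'$, the lemma follows.
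\end{proof}

\begin{proposition} \label{Psmooth}
If $X$ is a smooth model of $K$, then $H^*(X) \to H^*(K)$ is an isomorphism.
\end{proposition}

\begin{proof}
By Lemma \ref{Lline} and induction, every point of $(\PP^1)^n$ is good. Each point of $X$ has a neighborhood which is \'etale over $(\PP^1)^n$, and so is good by Lemma \ref{Letale}. Let $f: X' \to X$ run over the models dominating $X$. Then $f_* \Fp=\Fp$ and, by proper base change, $\varinjlim R^i f_* \Fp=0$ for $i>0$. The result follows by taking the direct limit of the Leray spectral sequences.
\end{proof}

\begin{remark}
For a modification between two smooth varieties, Chatzistamatiou and R\"ulling \cite{CR} proved the stronger statement that $R^i f_* \mathcal{O}=0$ for $i>0$. We need to allow singular models, because a finite subgroup of $\Aut_k(K)$ is not known to act regularly on a smooth one.
\end{remark}

\section{Birational actions of groups of Lie type}

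Recall that $\Bir(X)$ is isomorphic to $\Aut_k(K)$ when $K$ is the function field of $X$. This section contains the proof of Theorem \ref{Tmain}. We first study the fixed loci of $p$-subgroups on the system of models of $K$, in Sections \ref{Ssmith} to \ref{Sneutral}. In Section \ref{Sstruct}, these loci are assembled along the poset of $p$-subgroups. The last two subsections specialize to groups of Lie type.

\subsection{Background on Smith theory} \label{Ssmith}

Let $G$ be a finite subgroup of $\Aut_k(K)$. A {\it $G$-model} is a model on which $G$ acts regularly. The $G$-models are cofinal among all models: given a model, normalize the closure of the diagonal in the product of its $G$-translates.

A {\it closed family} $\bZ$ assigns to each $G$-model $X$ a closed subset $Z \subset X$, in such a way that the transition maps carry these subsets into one another. The family of the $G$-models themselves is denoted $\bX$. If $H \leq G$, the points of $\bZ$ fixed by $H$ form a closed family $\bZ^H$.

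For closed subsets $Z' \subset Z \subset X$, let $\mathbb{F}_{Z,Z'}$ be the constant sheaf $\Fp$ on $Z - Z'$, extended by zero to $X$. For closed families $\bZ' \subset \bZ$, define
\[
H^i(\bZ, \bZ')=\varinjlim H^i(X, \mathbb{F}_{Z,Z'}), \qquad w(\bZ, \bZ')=\sum_{i \geq 0} (i+1) \dim H^i(\bZ, \bZ').
\]
We omit $Z'$ or $\bZ'$ when it is empty. These groups vanish for $i>n$. They satisfy the exact sequence of a triple and the Mayer--Vietoris sequence, since direct limits are exact. Note that $H^*(\bX)=H^*(K)$.

The next lemma is Floyd's refinement \cite{Floyd} of the Smith inequalities; see \cite{Rickard} for Smith theory in \'etale cohomology. We give the proof, since it is needed for direct limits.

\begin{lemma} \label{Lsmith}
Let $P \leq G$ be a $p$-group which preserves $\bZ$ and $\bZ'$. Suppose that $w(\bZ, \bZ')$ is finite.
\begin{description}
\item{(i)} Then $w(\bZ^P, \bZ'^P) \leq w(\bZ, \bZ')$. If equality holds, then restriction $H^*(\bZ, \bZ') \to H^*(\bZ^P, \bZ'^P)$ is an isomorphism.
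\item{(ii)} The Euler characteristics of $(\bZ, \bZ')$ and $(\bZ^P, \bZ'^P)$ are congruent modulo $p$.
\end{description}
\end{lemma}

\begin{proof}
By induction along a composition series, we may assume that $P$ acts on $\bZ$ through a quotient $\langle \sigma \rangle$ of order $p$. Let $\tau=1-\sigma$ and $\eta=\tau^{p-1}$ in $\Fp[\langle \sigma \rangle]$. For a $G$-model $X$, let $\pi: X \to X/P$ be the quotient map, and set
\[
\cF=\pi_* \mathbb{F}_{Z,Z'}, \qquad \cG=\pi_* \mathbb{F}_{Z^P, Z'^P}.
\]
A nonzero stalk of $\cF$ is $\Fp$ at the image of a fixed point and is $\Fp[\langle \sigma \rangle]$ elsewhere. Hence, if $(\rho, \rho')$ is $(\tau, \eta)$ or $(\eta, \tau)$, there is an exact sequence
\begin{equation} \label{Esmith}
0 \to \rho' \cF \to \cF \to \rho \cF \oplus \cG \to 0.
\end{equation}
These sequences are compatible with the transition maps.

Let $a_i$, $a'_i$, $b_i$, $c_i$ be the dimensions of the direct limits of the $i$-th cohomology groups of $\rho\cF$, $\rho'\cF$, $\cF$, $\cG$ respectively. They vanish for $i>n$, and \eqref{Esmith} gives $a_i+c_i \leq b_i+a'_{i+1}$. Descending induction, for both choices of $\rho$ at once, yields
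\begin{equation} \label{Efloyd}
a_j+\sum_{i \geq j} c_i \leq \sum_{i \geq j} b_i \qquad \text{for all } j \geq 0.
\end{equation}
Summing over $j$ gives the inequality in (i). If equality holds, then all $a_j$ vanish for both choices of $\rho$, and \eqref{Esmith} shows that restriction is an isomorphism.

The powers of $\tau$ filter the kernel of $\cF \to \cG$ with $p$ quotients, each naturally isomorphic to $\eta \cF$. The limit cohomology of $\eta\cF$ is finite dimensional by \eqref{Efloyd}, and (ii) follows.
\end{proof}

\subsection{Finiteness of $H^*(K)$}

\begin{lemma} \label{Lquot}
If $H^*(K)$ is finite dimensional and $G \leq \Aut_k(K)$ is finite, then $H^*(K^G)$ is finite dimensional.
\end{lemma}

\begin{proof}
The models of $K^G$ are the quotients $X/G$ of the $G$-models of $K$. First let $|G|=p$. In the notation of the previous proof, with $\bZ=\bX$ and $\bZ'$ empty, there is an exact sequence $0 \to \eta\cF \to \Fp \to \cG \to 0$ on $X/G$. So the result follows from \eqref{Efloyd}. The case of a $p$-group follows by induction.

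In general, let $P$ be a Sylow $p$-subgroup of $G$ and let $\pi: X \to X/G$ be the quotient map. Summing over the cosets of $P$ defines a map $(\pi_* \Fp)^P \to (\pi_* \Fp)^G=\Fp$ whose restriction to $\Fp$ is multiplication by $[G:P]$. So $H^*(X/G) \to H^*(X/P)$ is injective, and thus $H^*(K^G)$ embeds in $H^*(K^P)$.
\end{proof}

\begin{proposition} \label{Pfinite}
For every finitely generated extension $K$ of $k$, the space $H^*(K)$ is finite dimensional.
\end{proposition}

\begin{proof}
By \cite[Thm.\ 7.3]{dJ}, there are a finite extension $L$ of $K$ which has a smooth model and a finite group $\Gamma \leq \Aut_K(L)$ such that $K'=L^\Gamma$ is purely inseparable over $K$. By Lemma \ref{Lfacts}(ii), Proposition \ref{Psmooth} and Lemma \ref{Lquot}, the space $H^*(K')$ is finite dimensional.

The normalization in $K'$ of a model of $K$ maps to that model by a finite universal homeomorphism. These normalizations are cofinal among the models of $K'$. Indeed, $K'^{p^e} \subset K$ for some $e$, and each model of $K'$ is the normalization of a model of $K'^{p^e}$. Thus $H^*(K) \cong H^*(K')$ by Lemma \ref{Lfacts}(iii).
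\end{proof}

\subsection{Neutral $p$-subgroups} \label{Sneutral}

\begin{definition}
A finite $p$-subgroup $P$ of $\Aut_k(K)$ is {\it neutral} if $H^*(\bX, \bX^P)=0$; equivalently, if restriction $H^*(K) \to H^*(\bX^P)$ is an isomorphism. An element of $p$-power order is neutral if it generates a neutral subgroup.
\end{definition}

By cofinality, the definition does not depend on the finite group $G \geq P$ used to define $\bX$. It is invariant under conjugation in $\Aut_k(K)$.

\begin{lemma} \label{Lneutral}
Let $P$ be a finite $p$-subgroup of $\Aut_k(K)$. There is a subgroup $P^\circ \leq P$ such that a subgroup of $P$ is neutral if and only if it is contained in $P^\circ$. The normalizer of $P$ normalizes $P^\circ$.
\end{lemma}

\begin{proof}
Let $A \leq P$ be neutral and let $B \leq P$ normalize $A$. Lemma \ref{Lsmith}(i), applied to the action of $B$ on $(\bX, \bX^A)$, shows that $H^*(\bX^B, \bX^{AB})=0$. So $B$ is neutral if and only if $AB$ is. In particular, subgroups of neutral groups are neutral, and the product $P^\circ$ of all neutral normal subgroups of $P$ is neutral. The normalizer of $P$ normalizes $P^\circ$.

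It remains to show that $P^\circ$ contains every neutral $A \leq P$. This is clear if $A=P$. Otherwise $A$ lies in a maximal subgroup $M$ of $P$, and $A \leq M^\circ$ by induction on the order. Since $M$ is normal in $P$, so is $M^\circ$. Thus $M^\circ \leq P^\circ$.
\end{proof}

The spectral sequence count in the next proof follows Mann and Su \cite{MS}, who used it for actions on compact manifolds.

\begin{proposition} \label{Pindex}
There is a constant $c$, depending only on $K$, with the following property. If $P$ is a finite $p$-subgroup of $\Aut_k(K)$, then every elementary abelian subgroup of $P/P^\circ$ has order at most $c$.
\end{proposition}

\begin{proof}
Let $w=w(\bX)$, which is finite by Proposition \ref{Pfinite}. By Lemma \ref{Lsmith}(i), $w(\bX^H) \leq w$ for every $H \leq P$. Let $M/P^\circ$ be an elementary abelian subgroup of $P/P^\circ$.

\paragraph{Claim:} There is a constant $c_0$, depending only on $p$, $n$ and $w$, such that if $P^\circ < D \leq M$, then there is a subgroup $H$ with $P^\circ \leq H < D$, $[D:H] \leq c_0$ and $w(\bX^H) > w(\bX^D)$.

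\medskip

Starting from $D=M$, the claim can be applied at most $w$ times before $P^\circ$ is reached. So it implies the proposition, with $c=c_0^w$.

To prove the claim, note that $H^*(\bX^{P^\circ}, \bX^D) \neq 0$, since $P^\circ$ is neutral and $D$ is not. Choose $H$ maximal subject to $P^\circ \leq H \leq D$ and $H^*(\bX^H, \bX^D) \neq 0$. Then $H$ is a proper normal subgroup of $D$, and $w(\bX^H) > w(\bX^D)$ by Lemma \ref{Lsmith}(i).

Let $\bY$ be the union of the families $\bX^J$ with $H < J \leq D$. This collection of families is closed under intersection, and $H^*(\bX^J, \bX^D)=0$ for each $J$ by the choice of $H$. By the Mayer--Vietoris sequence, $H^*(\bY, \bX^D)=0$. Hence
\[
V^*:=H^*(\bX^H, \bY) \cong H^*(\bX^H, \bX^D)
\]
is nonzero and has dimension at most $2w$. Let $E=D_1/H$ be the kernel of the action of $D/H$ on $V^*$. Its index in $D/H$ is at most $|\mathrm{GL}_{2w}(\Fp)|$. It remains to bound the rank $s$ of $E$, and we may assume that $s \geq 1$.

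On each model, $E$ acts freely on $X^H - Y$. So the direct image $\cF$ of $\mathbb{F}_{X^H, Y}$ on $X/D_1$ has stalks which are free $\Fp[E]$-modules. Thus there is a spectral sequence
\[
E_2^{a,b}=H^a(E, \Fp) \otimes V^b \ \Longrightarrow \ \varinjlim H^{a+b}(X/D_1, \cF^E),
\]
whose abutment vanishes for $a+b>n$. Let $b$ be minimal with $V^b \neq 0$. No nonzero differential leaves the row $b$. So $E_2^{n+1,b}$ is killed by incoming differentials, which come from distinct rows and from columns $a \leq n-1$. Since $\dim H^a(E, \Fp)=\binom{a+s-1}{a}$, this gives
\[
\binom{n+s}{n+1} \leq 2w \binom{n+s-2}{n-1}.
\]
Equivalently, $(n+s)(n+s-1) \leq 2wn(n+1)$. This bounds $s$ and proves the claim.
\end{proof}

\subsection{A structural result on finite groups of birational transformations} \label{Sstruct}

For a finite group $G$, let $\Sp(G)$ be the poset of nontrivial $p$-subgroups of $G$. We regard it as the simplicial complex whose simplices are the chains $P_0 < \cdots < P_a$, and take its cohomology with coefficients in $\Fp$.

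\begin{lemma} \label{Lborel}
Let $G \leq \Aut_k(K)$ be finite. There is a $G$-model on which the stabilizer of every point has a normal Sylow $p$-subgroup. Every $G$-model which dominates it has the same property.
\end{lemma}

\begin{proof}
Let $W$ be a faithful finite dimensional representation of $G$ over $k$. By Galois descent, $W \otimes_k K$ has a $K$-basis of $G$-invariant vectors. This basis defines a $G$-equivariant rational map from any $G$-model to the variety of complete flags in $W$. The normalization of the closure of its graph is a $G$-model on which the map is a morphism. On this model, and on any which dominates it, each stabilizer lies in a Borel subgroup of $\mathrm{GL}(W)$. Its intersection with the unipotent radical is a normal Sylow $p$-subgroup.
\end{proof}

We work in the following setting.

\begin{notation} \label{Nsetup}
Let $K$ be a finitely generated extension of $k$ of transcendence degree $n$, and let $t$ be the largest integer with $H^t(K) \neq 0$. Let $G$ be a finite subgroup of $\Aut_k(K)$ and let $r \geq 1$. Suppose that:
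\begin{description}
\item{(i)} a Sylow $p$-subgroup of $G$ is neutral;
\item{(ii)} $H^{r-1}(\Sp(G)) \neq 0$.
\end{description}
\end{notation}

By Lemma \ref{Lneutral} and the Sylow Theorem, condition (i) implies that all $p$-subgroups of $G$ are neutral.

\begin{theorem} \label{Tstruct}
In the setting of Notation \ref{Nsetup}:
\begin{enumerate}
\item $n \geq r+t$;
\item if $k \subset L \subset K$ is a $G$-stable subfield on which $G$ acts faithfully, then $L$ has transcendence degree at least $r$ over $k$.
\end{enumerate}
\end{theorem}

\begin{remark}
The comparison of $\Sp(G)$ with the union of the fixed sets of the $p$-subgroups is due to Brown \cite{Brown}, for actions on simplicial complexes. On a curve, it takes a simple form: if every element of order $p$ has a single fixed point, then distinct Sylow $p$-subgroups meet trivially. This is used in \cite{GK, GMP} to restrict the automorphism groups of such curves.
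\end{remark}

\begin{proof}[Proof of Theorem \ref{Tstruct}]
Let $X$ be a projective variety with a faithful action of $G$. Define a complex of sheaves $\cC_X$ on $X$ by
\[
\cC_X^a=\bigoplus_{P_0 < \cdots < P_a} \mathbb{F}_{X^{P_a}},
\]
where the sum is over the $a$-simplices of $\Sp(G)$ and the differential is the alternating sum of the restriction maps. It is a quotient of the complex of constant sheaves on $X$ given by the cochains of $\Sp(G)$. So there is a map to hypercohomology
\[
\theta_X: \bigoplus_{a+b=j} H^a(\Sp(G)) \otimes H^b(X) \to \mathbb{H}^j(X, \cC_X),
\]
which is compatible with pullback along equivariant morphisms.

Let $X$ run over the $G$-models of $K$. Since all $p$-subgroups of $G$ are neutral, the quotient map induces, in each degree $a$, an isomorphism on the direct limit of cohomology. Comparing the hypercohomology spectral sequences shows that $\varinjlim \theta_X$ is an isomorphism.

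Next, the stalk of $\cC_X$ at a point $x$ is the cochain complex of $\Sp(G_x)$, where $G_x$ is the stabilizer of $x$. Suppose that every $G_x$ has a normal Sylow $p$-subgroup. Then $\Sp(G_x)$ is either empty or has a largest element, in which case it is contractible. So $\cC_X$ is quasi-isomorphic to a sheaf in degree $0$. This sheaf is supported on the union of the sets $X^P$ for $P \in \Sp(G)$, which is a proper closed subset of $X$. By Lemma \ref{Lfacts}(i),
\begin{equation} \label{Evanish}
\mathbb{H}^j(X, \cC_X)=0 \qquad \text{for } j \geq \dim X.
\end{equation}

By Lemma \ref{Lborel}, \eqref{Evanish} holds for a cofinal set of $G$-models of $K$. Since $H^{r-1}(\Sp(G)) \otimes H^t(K) \neq 0$, it follows that $r-1+t<n$. This proves (1).

For (2), let $Y$ be a $G$-model of $L$ as in Lemma \ref{Lborel}. The $G$-models of $K$ which map to $Y$ are cofinal. So the injection $H^{r-1}(\Sp(G)) \to \varinjlim \mathbb{H}^{r-1}(X, \cC_X)$ factors through $\mathbb{H}^{r-1}(Y, \cC_Y)$. This group is therefore nonzero, and \eqref{Evanish} for $Y$ gives $r-1< \dim Y$.
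\end{proof}

\subsection{The acyclic case} \label{Sacyclic}

By a finite group of Lie type in characteristic $p$, we mean a central quotient of a universal Chevalley, Steinberg, Suzuki or Ree group over a finite field of characteristic $p$. Its Lie rank $r$ is the rank of its $BN$-pair. For such a group $G$, the complex $\Sp(G)$ is homotopy equivalent to the Tits building \cite[Prop.\ 2.1 and Thm.\ 3.1]{Quillen}. By the Solomon--Tits theorem \cite{Solomon}, the building is homotopy equivalent to a nonempty wedge of spheres of dimension $r-1$. So $G$ satisfies condition (ii) of Notation \ref{Nsetup}.

When $K$ is acyclic, condition (i) is automatic.

\begin{proposition} \label{Pacyclic}
If $K$ is acyclic, then every finite $p$-subgroup of $\Aut_k(K)$ is neutral. Hence every finite group of Lie type in characteristic $p$ contained in $\Aut_k(K)$ has Lie rank at most $n$.
\end{proposition}

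\begin{proof}
Let $P$ be a finite $p$-subgroup. Here $w(\bX)=1$, and $w(\bX^P) \neq 0$ by Lemma \ref{Lsmith}(ii). So equality holds in Lemma \ref{Lsmith}(i), and $P$ is neutral. The second statement follows from Theorem \ref{Tstruct}(1).
\end{proof}

By Lemma \ref{Lfacts}(ii) and Proposition \ref{Psmooth}, $K$ is acyclic if it has a smooth model $Y$ with $H^i(Y, \mathcal{O}_Y)=0$ for all $i>0$. So Proposition \ref{Pacyclic} proves Theorem \ref{Tmain}(3).

Recall from \cite{BR} that the essential dimension $\mathrm{ed}_k(G)$ of a finite group is the least transcendence degree of a $G$-stable subfield $k \subset L \subset k(W)$ on which $G$ acts faithfully, where $W$ is a faithful representation of $G$.

\begin{proposition} \label{Ped}
If $H^{r-1}(\Sp(G)) \neq 0$, then $\mathrm{ed}_k(G) \geq r$. In particular, if $p=2$ and $m \geq 2$, then $\mathrm{ed}_k(\mathrm{GL}_m(\mathbb{F}_2))=m-1$.
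\end{proposition}

\begin{proof}
The field $k(W)$ is acyclic, so the inequality follows from Proposition \ref{Pacyclic} and Theorem \ref{Tstruct}(2). The group $\mathrm{GL}_m(\mathbb{F}_2)$ has Lie rank $m-1$. It acts faithfully on the projective space of its natural representation, which gives the matching upper bound.
\end{proof}

For comparison, the usual lower bound by the rank of an abelian subgroup of order prime to $p$ gives only $\lfloor m/2 \rfloor$ for $\mathrm{GL}_m(\mathbb{F}_2)$.

\subsection{Groups of Lie type acting on an arbitrary variety} \label{Smain}

Parts (1) and (2) of Theorem \ref{Tmain} are trivial when $n=0$. For $n \geq 1$, they are contained in the following sharper statement.

\begin{theorem}
Let $K$ be a finitely generated extension of $k$ of transcendence degree $n$, and let $t$ be the largest integer with $H^t(K) \neq 0$.
\begin{enumerate}
\item Let $\mathbf{G}$ be an absolutely almost simple group of $F$-rank $r$ over an infinite field $F$ of characteristic $p$. If there is a homomorphism $\mathbf{G}(F) \to \Aut_k(K)$ with finite kernel, then $r \leq n-t$.
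\item Up to isomorphism, $\Aut_k(K)$ contains only finitely many finite groups of Lie type in characteristic $p$ with Lie rank $r>n-t$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $c$ be the constant from Proposition \ref{Pindex}.

(1) We may assume that $r \geq 1$. By \cite[Thm.\ 7.2]{BT}, $\mathbf{G}$ contains a split almost simple $F$-subgroup of rank $r$. Replace $\mathbf{G}$ by the simply connected cover of this subgroup. Then $\mathbf{G}(F)$ is a universal Chevalley group, and is infinite and simple modulo its center. So the kernel of the homomorphism is central. In particular, each root subgroup $\{x_\alpha(a) \mid a \in F\}$ embeds in $\Aut_k(K)$.

Let $A$ be the set of $a \in F$ for which $x_\alpha(a)$ is neutral. Applying Lemma \ref{Lneutral} and Proposition \ref{Pindex} to the finite subgroups of the root subgroup shows that $A$ is an additive subgroup of $F$ of index at most $c$. Conjugation by the torus shows that $A$ is stable under multiplication by squares. The subring of $F$ generated by the squares is $F$ if $p$ is odd and is $F^2$ if $p=2$; in both cases it is an infinite field. Thus $F/A$ is a finite vector space over an infinite field, and so $A=F$.

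The image $G$ of $\mathbf{G}(\Fp)$ is a finite group of Lie type of rank $r$. It has a Sylow $p$-subgroup generated by elements $x_\alpha(1)$, and this subgroup is neutral by Lemma \ref{Lneutral}. By Theorem \ref{Tstruct}(1), $r \leq n-t$.

(2) Let $G \leq \Aut_k(K)$ be a group of Lie type over $\mathbb{F}_q$ with Lie rank $r>n-t$. It suffices to bound $q$ and $r$. We refer to \cite[Sections 2.3, 2.4 and 2.6]{GLS} for the structure of root subgroups and Levi subgroups.

By Theorem \ref{Tstruct}(1), a Sylow $p$-subgroup of $G$ is not neutral. It is generated by root subgroups, so some root subgroup $R$ is not neutral by Lemma \ref{Lneutral}. The group $R$ is a Sylow $p$-subgroup of a subgroup of $G$ of type $A_1$, ${}^2A_2$, ${}^2B_2$ or ${}^2G_2$. Let $T$ be a Cartan subgroup of this rank one group which normalizes $R$. There is a series $1=R_0 < \cdots < R_e=R$ of $T$-stable normal subgroups with the following property: each factor is the additive group of a field with at least $q$ elements, on which $T$ acts by multiplication through a subgroup of index at most $3$ in the multiplicative group.

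Let $j$ be minimal with $R_j \not\leq R^\circ$. Then $R_j R^\circ/R^\circ$ is a nonzero quotient of the $T$-module $R_j/R_{j-1}$. It is thus a vector space over the field generated by the image of $T$, and so has order at least $(q-1)/3$. It is also an elementary abelian subgroup of $R/R^\circ$. By Proposition \ref{Pindex}, $q \leq 3c+1$.

To bound $r$, suppose that $r \geq 9$ and $p^{r-2}>c$. Then $G$ is a classical group, and it has a Levi subgroup containing a central quotient of $\mathrm{SL}_r(\mathbb{F}_q)$ or $\mathrm{SL}_r(\mathbb{F}_{q^2})$. So $G$ contains $S=\mathrm{SL}_{r-1}(\Fp)$. The transvections in $S$ with a given center form, together with the identity, an elementary abelian group of order $p^{r-2}$. By Proposition \ref{Pindex}, one of them is neutral. All transvections are conjugate in $S$, so all are neutral. A Sylow $p$-subgroup of $S$ is generated by transvections, and so is neutral by Lemma \ref{Lneutral}. Since $S$ has Lie rank $r-2$, Theorem \ref{Tstruct}(1) gives $r-2 \leq n$. Thus $r$ is bounded as well.
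\end{proof}

\begin{remark}
The bound $n-t$ is attained for all $n>t \geq 0$. If $A$ is an ordinary abelian variety of dimension $t$, then the cohomology of $\PP^{n-t} \times A$ with coefficients in $\Fp$ has top degree $t$, and $\mathrm{PGL}_{n-t+1}(k)$ acts faithfully on this variety.
\end{remark}

\end{document}
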